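\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{term}{Terminology}
\numberwithin{equation}{section}

\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\title[Symmetry of constant mean curvature hypersurfaces]{Symmetry of constant mean curvature hypersurfaces in Schwarzschild--de Sitter and Kerr--de Sitter spacetimes}
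\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every closed spacelike hypersurface of constant mean curvature in a spatially compact Schwarzschild--de Sitter spacetime is spherically symmetric, and that every such hypersurface in a spatially compact Kerr--de Sitter spacetime is axisymmetric. This removes the symmetry assumption from the classification of Beig and Heinzle. The proof rests on a monotonicity formula in a Ricci-flat spacetime with two more dimensions.
\end{abstract}
\maketitle

\section{Introduction}
A basic fact in mathematical relativity is the uniqueness of constant mean curvature slices \cite{BF,MT}. Under the timelike convergence condition, a spatially compact globally hyperbolic spacetime contains at most one closed spacelike hypersurface with a given nonzero constant mean curvature. Every Killing field is therefore tangent to it. A positive cosmological constant violates this condition. If the Ricci tensor of the $(n+1)$-dimensional spacetime is $n$ times the metric, the maximum principle still gives uniqueness for $|H|>n$ \cite{Ge}, but uniqueness can fail for $|H|<n$.

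For de Sitter spacetime, the right substitute was conjectured by Goddard \cite{Go} and proved for closed hypersurfaces by Montiel \cite{M1} (see also \cite{Ak}): they are round spheres. This was extended in \cite{ARS,M2} to spacetimes with a closed conformal timelike vector field and a suitable curvature condition. Black hole spacetimes are not covered by these results. Beig and Heinzle \cite{BH} and Heinzle \cite{H} determined the constant mean curvature slicings of spatially compact Schwarzschild--de Sitter spacetimes, assuming that the slices are spherically symmetric. Chru\'sciel and Gicquaud \cite{CG} proved symmetry for solutions of the constraint equations on $S^1\times S^2$ whose conformal data are already symmetric. Brendle's theorem \cite{B} concerns hypersurfaces inside a static time slice. To our knowledge, it has remained open whether these spacetimes contain slices of constant mean curvature without symmetry. We show that they do not, and we treat rotating black holes as well.

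We first describe the spacetimes. Let $n\ge3$, $m\ne0$ and $a\ge0$, with $a=0$ if $n\ge4$. Put
\[ \Delta=(r^2+a^2)(1-r^2)-2mr^{4-n},\qquad h=\frac{\Delta}{r^2+a^2}. \]
For $a=0$ we set $y=0$ and take the Schwarzschild--de Sitter metric
\[ \bar g=-h\,dt^2+h^{-1}dr^2+r^2g_{S^{n-1}}. \]
For $a>0$ we set $y=a\cos\theta$ and take the Kerr--de Sitter metric
\begin{align*}
\bar g&=(r^2+y^2)\Big(\frac{dr^2}{\Delta}+\frac{d\theta^2}{1+y^2}\Big)-\frac{\Delta}{r^2+y^2}\Big(dt-\frac{a\sin^2\theta}{1+a^2}d\phi\Big)^2\\
&\quad+\frac{(1+y^2)\sin^2\theta}{r^2+y^2}\Big(a\,dt-\frac{r^2+a^2}{1+a^2}d\phi\Big)^2.
\end{align*}
In both cases $\overline{Ric}=n\bar g$. A \emph{rotation} is an element of $SO(n)$ if $a=0$ and a translation of $\phi$ if $a>0$.

\begin{assumption}\label{spacetime}
$(V,\bar g)$ is of one of the following two types.
\begin{enumerate}
\item[(I)] Here $m>0$, and $\Delta$ has simple zeros $0<r_b<r_c$ and is positive between them. Let $r_-$ be the zero of $\Delta$ in $(0,r_b)$ if $a>0$, and $r_-=0$ if $a=0$. Copies of the blocks $r_-<r<r_b$, $r_b<r<r_c$ and $r>r_c$ are glued by Kruskal extensions into the usual infinite chain \cite{BH,Bo}. Then $V$ is the quotient by an isometry that shifts the chain and acts on the coordinates by a translation of $t$ and a rotation.
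\item[(II)] $V$ is the quotient of a region $r\in I$, where $I\subset(0,\infty)$ is an open interval on which $\Delta<0$, by a nontrivial translation of $t$ composed with a rotation.
\end{enumerate}
\end{assumption}

Type (I) models closed universes that contain black holes. For $a=0$ and $n=3$, type (II) gives Kantowski--Sachs spacetimes, as in \cite{H}.

\begin{term}
A \emph{closed CMC hypersurface} is a smooth, compact, connected, immersed spacelike hypersurface without boundary whose mean curvature $H$ is constant. Here $H$ is the trace of the second fundamental form with respect to the future unit normal.
\end{term}

The classification in \cite{BH} reads as follows in our normalization.

\begin{theorem}[{\cite[Sections 2--5]{BH}}]\label{BH}
Let $n=3$ and $a=0$, and let $V$ be of type (I), with a shift by one period and no rotation. Up to the flow of $\pl_t$, the embedded spherically symmetric closed CMC hypersurfaces of $V$ form a single one-parameter family, along which $H$ increases strictly from $-3$ to $3$.
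\end{theorem}

Our main results are the following two theorems. They require no condition on the value of $H$, and no stability or smallness hypothesis.

\begin{theorem}\label{SdS}
Let $V$ satisfy Assumption \ref{spacetime} with $a=0$. Then every closed CMC hypersurface in $V$ is spherically symmetric.
\end{theorem}

\begin{theorem}\label{KdS}
Let $V$ satisfy Assumption \ref{spacetime} with $a>0$. Then every closed CMC hypersurface in $V$ is axisymmetric.
\end{theorem}

Theorems \ref{BH} and \ref{SdS} combine to a complete classification.

\begin{cor}
Let $V$ be as in Theorem \ref{BH}. Up to the flow of $\pl_t$, it contains exactly one embedded closed CMC hypersurface for each $H\in(-3,3)$, and none with $|H|\ge3$.
\end{cor}

Theorem \ref{SdS} fails in de Sitter spacetime, where a boost carries a symmetric sphere to one that is not invariant under the given $SO(n)$. The conclusion also does not extend to the Killing field $\pl_t$, which is not tangent to the hypersurfaces in Theorem \ref{BH}.

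In Section 2 we attach to $V$ a Ricci-flat spacetime $M$ with two additional coordinates $s$ and $\psi$. It is obtained from known higher-dimensional black hole metrics by a complex substitution, and it carries a closed conformal Killing--Yano tensor. In Section 3 we find a quantity that decreases along certain null hypersurfaces of $M$ and that equals a mean curvature in $V$ on a given level set of $s$. Conformal Killing--Yano tensors and monotonicity along null hypersurfaces were used for rigidity by Wang, Wang and Zhang \cite{WWZ}, whose formula is an integral one for submanifolds of codimension 2 in the physical spacetime. In Section 4 we lift a closed CMC hypersurface to each level set of $s$ and rule out causal curves that return to the lift. This step is a two-point maximum principle, of the kind surveyed in \cite{An}. The symmetry appears when the level set collapses. The regularity and curvature of $M$ are treated in the appendix.

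\section{Geometry of the auxiliary spacetime}
\subsection{The metric}
The spacetime $V$ is an $S^{n-1}$-bundle over the Lorentzian surface $B$ with metric $g_B=-h\,dt^2+h^{-1}dr^2$. Introduce coordinates $s>a$ and $\psi\in S^1$, and let
\[ p(\lambda)=(\lambda-a^2)(1+\lambda),\qquad T(\lambda)=(a^2-\lambda)\pl_t+a(1+a^2)\pl_\phi+p(\lambda)\pl_\psi. \]
Define three quadratic forms on covectors by
\begin{gather*}
G_r=\Delta\,\pl_r^2-\frac{T(-r^2)^2}{\Delta},\qquad G_s=p(s^2)\pl_s^2+\frac{T(s^2)^2}{p(s^2)},\\
G_y=-p(y^2)\pl_y^2-\frac{T(y^2)^2}{p(y^2)}\ \text{ if }a>0,\qquad G_y=g_{S^{n-1}}^{-1}\ \text{ if }a=0.
\end{gather*}
The forms $G_y$ and $G_s$ are nonnegative. Deleting $\pl_\psi$ from $(G_r+G_y)/(r^2+y^2)$ gives $\bar g^{-1}$. We define a Lorentzian metric $g=\la\,,\ra$ by
\begin{equation}\label{g}
g^{-1}=\frac{G_r}{(r^2+y^2)(r^2+s^2)}+\frac{G_y}{(r^2+y^2)(s^2-y^2)}+\frac{G_s}{(r^2+s^2)(s^2-y^2)}.
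\end{equation}
Its connection is denoted by $\na$, and we use $g$ to identify vectors and covectors. The three terms give an orthogonal splitting $E_1\oplus E_2\oplus E_3$ of the tangent space, in which $E_1$ is a Lorentzian plane and $E_3$ is a Euclidean plane. We write $W_i$ for the components of a vector $W$. Let $Q$ be the endomorphism with eigenvalues $-r^2$, $y^2$, $s^2$ on $E_1$, $E_2$, $E_3$, so that $\tr Q=2(s^2+y^2-r^2)$. Let $\zeta$ be the Killing field $\pl_\psi$.

We regard $(a,\infty)\times S^{n-1}$ as a dense open subset of $\R^n$. For $a=0$ we use polar coordinates, and for $a>0$ we use
\begin{equation}\label{x}
x_1+ix_2=\sqrt{s^2-a^2}\,\sin\theta\,e^{i\phi},\qquad x_3=s\cos\theta.
\end{equation}
The following facts are proved in the appendix.

\begin{prop}\label{structure}
The metric $g$ and the tensor $Q$ extend smoothly to an $(\R^n\times S^1)$-bundle $M$ over $B$, on which $g$ is Lorentzian and Ricci-flat. Moreover:
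\begin{enumerate}
\item Near each point of a dense open set, $Q=-F^2$ for a skew endomorphism field $F$ satisfying
\begin{equation}\label{CKY}
(\na_XF)Y=\la\zeta,Y\ra X-\la X,Y\ra\zeta.
\end{equation}
\item On $\{s>a\}$, the endomorphism $\na\zeta$ preserves each $E_i$. It is invertible on $E_3$ everywhere, on $E_1$ where $y=0$, and on $E_2$ where $y\ne0$.
\end{enumerate}
\end{prop}

Let $\pi:\{s>a\}\to V$ be the map that forgets $s$ and $\psi$. By \eqref{g}, every vector $k$ satisfies
\begin{equation}\label{two forms}
\la(s^2-Q)k,k\ra=\frac{G_r(k)+G_y(k)}{r^2+y^2},\qquad \la(r^2+Q)k,k\ra=\frac{G_y(k)+G_s(k)}{s^2-y^2}.
\end{equation}
If $\zeta u=0$, then $u$ is a function on $V$ for each fixed $s$, and its gradient $\bar\na u$ in $V$ is
\begin{equation}\label{projection}
\bar\na u=d\pi\big((s^2-Q)\na u\big).
\end{equation}

\subsection{A time function}
\begin{lemma}\label{time}
There is a smooth proper surjection $\cT:B\to\R$ whose gradient is timelike both in $V$ and in $M$. For each compact interval $J$, the oscillation of $\operatorname{arsinh}s$ along causal curves in $\{\cT\in J\}\subset M$ is uniformly bounded.
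\end{lemma}
\begin{proof}
We first find $\cT$ with
\begin{equation}\label{T}
G_r(d\cT)+(r^2+a^2)(\pl_t\cT)^2<0.
\end{equation}
In type (II), any diffeomorphism $\cT(r)$ from $I$ onto $\R$ will do. In type (I) we have $h<1$, and \eqref{T} says that $d\cT$ is timelike for the smooth Lorentzian metric
\[ g_B-dr^2=-h\,dt^2+h^{-1}dR^2,\qquad dR=\sqrt{1-h}\,dr. \]
The tortoise coordinates $\int dR/h$ and $\int dr/h$ differ by a function that is smooth at $r_b$ and $r_c$. Hence this metric is again a quotient of a Kruskal chain. The blocks with $h>0$ are full causal diamonds, and each other block is attached along its two past or its two future edges. A curve that runs through the bifurcation points and has constant $t$ in each diamond is a Cauchy curve of the chain, and it can be chosen invariant under the shift. So $(B,g_B-dr^2)$ is globally hyperbolic with a compact Cauchy curve. By \cite{BS}, it has a smooth function $\cT$ onto $\R$ with timelike gradient whose level sets are Cauchy, and $B\cong\R\times S^1$ with $\cT$ as first coordinate.

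Now $G_y(d\cT)\le(a^2-y^2)(\pl_t\cT)^2$ and $G_s(d\cT)\le(s^2-a^2)(\pl_t\cT)^2$. Thus $d\cT$ is timelike in $V$, and
\[ |\na\cT|^2\le\frac{G_r(d\cT)+(r^2+a^2)(\pl_t\cT)^2}{(r^2+y^2)(r^2+s^2)}\le-\frac{1}{C^2(r^2+s^2)} \]
on $\{\cT\in J\}$ for some $C$. The function $\varrho=\operatorname{arsinh}s$ satisfies $\la\na\varrho,\na\cT\ra=0$ and $|\na\varrho|^2\le(r^2+s^2)^{-1}$ on $\{s>a\}$. Hence $|d\varrho|\le C|d\cT|$ on causal vectors there, which gives the last assertion.
\end{proof}

We choose the sign of $\cT$ and the time orientation of $M$ so that $\cT$ increases to the future in both spacetimes. The time orientation of a causal vector is that of its $E_1$ component. So in \eqref{projection}, if $\na u$ is causal and future-directed, then so is $\bar\na u$.

\subsection{Null geodesics}
\begin{defn}
A vector $k$ in $M$ is \emph{normalized} if $\la k,k\ra=0$, $\la k,\zeta\ra=0$ and $\la Qk,k\ra=1$. A smooth function $u$ on an open subset of $M$ is \emph{admissible} if $\na u$ is normalized everywhere.
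\end{defn}

Equation \eqref{CKY} gives
\begin{equation}\label{trQ}
X(\tr Q)=-4\la\zeta,FX\ra,\qquad \la(\na_XQ)X,X\ra=\tfrac12\la X,X\ra\,X(\tr Q).
\end{equation}
The second identity holds on all of $M$ by continuity. Hence a geodesic whose velocity is normalized at one point has normalized velocity everywhere.

\begin{lemma}\label{convex}
Along a geodesic with normalized velocity $k$, we have $\ddot s>0$ at every point where $s>a$ and $\dot s=0$.
\end{lemma}
\begin{proof}
By \eqref{two forms}, the Hamiltonian of the geodesic flow is
\[ \frac{1}{2(r^2+s^2)}\Big[\frac{G_r+G_y+r^2+y^2}{r^2+y^2}+\frac{G_y+G_s-s^2+y^2}{s^2-y^2}\Big], \]
and both numerators vanish at $k$. Let $k_s$ be the momentum conjugate to $s$, and let $U=(r^2+s^2)(s^2-y^2)$. Then $U\dot s=p(s^2)k_s$ and $2U\dot k_s=-\pl_s(G_s-s^2)$. At a point with $\dot s=0$ it follows that $\ddot s$ is a positive multiple of $w'(s^2)$, where
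\[ w(\lambda)=\lambda-\frac{\la k,T(\lambda)\ra^2}{p(\lambda)}=\lambda+c_0-\frac{c_1}{\lambda-a^2}+\frac{c_2}{1+\lambda}. \]
Here we used that $\la k,T(\lambda)\ra$ is affine in $\lambda$, because $\la k,\zeta\ra=0$. The constants $c_1=\la k,T(a^2)\ra^2/(1+a^2)$ and $c_2=\la k,T(-1)\ra^2/(1+a^2)$ are nonnegative.

At such a point,
\[ w(s^2)=s^2-G_s(k)=y^2+G_y(k)\ge w(y^2). \]
This includes the case $y^2=a^2$, in which $T(a^2)$ vanishes at the point, $c_1=0$ and $w(y^2)=y^2$. Since $y^2\le a^2<s^2$, dividing by $s^2-y^2$ gives $c_2\le(1+s^2)(1+y^2)$. Therefore $w'(s^2)\ge1-c_2(1+s^2)^{-2}>0$.
\end{proof}

\section{A monotonicity formula}
Let $u$ be admissible. We write $k=\na u$ and $\chi X=\na_Xk$. The endomorphism $\chi$ is symmetric, and
\begin{equation}\label{chi}
\chi k=0,\qquad \chi\zeta=\na_k\zeta,
\end{equation}
since $|k|^2=0$ and $[\zeta,k]=0$. For a constant $\beta>a$, define
\[ A=\beta^2-Q,\qquad \cH[u]=\dv(Ak)+\tfrac12k(\tr Q),\qquad \cD[u]=\tr(A\chi^2). \]

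By \eqref{two forms}, $\bar\na u$ is a unit timelike vector. Hence $\bar\Box u$, computed in $V$ at fixed $s$, is the mean curvature of the level sets of $u$ with respect to $\bar\na u$.

\begin{lemma}\label{mean curvature}
On $\{s=\beta\}$ we have $\cH[u]=\bar\Box u$.
\end{lemma}
\begin{proof}
By \eqref{volume}, the volume form of $g$ is a constant multiple of
\[ (r^2+s^2)(s^2-y^2)s^{n-3}\,d\mathrm{vol}_{\bar g}\,ds\,d\psi. \]
The field $Y=(s^2-Q)k$ is invariant under $\zeta$. It satisfies $Y(s)=0$, $Y(r^2)=(r^2+s^2)k(r^2)$ and $Y(y^2)=(s^2-y^2)k(y^2)$. With \eqref{projection} we obtain
\[ \dv Y=\bar\Box u+k(r^2)-k(y^2). \]
On $\{s=\beta\}$ this gives $\dv(Ak)=\dv Y-k(s^2)=\bar\Box u-\frac12k(\tr Q)$.
\end{proof}

The next identity is a nonlinear relative of Carter's theorem \cite{Ca} on second order operators that commute with the wave operator.

\begin{prop}\label{monotonicity}
Let $u$ be admissible and let $\sigma=-\frac14k(\tr Q)$. Then
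\begin{equation}\label{main identity}
\chi Qk=\sigma k,\qquad k(\cH[u])=-\cD[u].
\end{equation}
\end{prop}
\begin{proof}
By continuity we may work where $F$ is defined. Let $v=Fk$ and $\Theta=\dv k$. Then $|v|^2=1$, $\la v,k\ra=0$, $Qk=-Fv$, and $\sigma=\la\zeta,v\ra$ by \eqref{trQ}. Equation \eqref{CKY} gives
\begin{equation}\label{dv}
\na_Xv=-\la X,k\ra\zeta+F\chi X.
\end{equation}
Pairing this with $v$ gives $\chi Qk=\sigma k$. Taking $X=k$ gives $\na_kv=0$, so that $\na_k(Qk)=-(\na_kF)v=-\sigma k$. Thus $[k,Qk]=-2\sigma k$. The divergence of this equation is
\begin{equation}\label{commutator}
k(\dv Qk)-(Qk)\Theta=-2k\sigma-2\sigma\Theta.
\end{equation}

Since $g$ is Ricci-flat, $\dv\chi=\na\Theta$. From \eqref{dv}, \eqref{CKY} and \eqref{chi} we get $|\na v|^2=\tr(Q\chi^2)$ and
\[ \Box v=-\Theta\zeta-\na_k\zeta+(\chi\zeta-\Theta\zeta)+F\na\Theta=-2\Theta\zeta+F\na\Theta. \]
Applying the wave operator to the equation $|v|^2=1$ therefore yields
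\[ 0=\tr(Q\chi^2)-2\sigma\Theta+(Qk)\Theta. \]
Together with \eqref{commutator}, this shows that $k(\dv Qk+2\sigma)=-\tr(Q\chi^2)$. The Raychaudhuri equation reads $k\Theta=-\tr(\chi^2)$. As $\cH[u]=\beta^2\Theta-\dv Qk-2\sigma$, the second identity follows.
\end{proof}

We now determine the sign of $\cD[u]$. The vectors $k$ and $Qk$ span a Lorentzian plane. Let $\cS$ be its orthogonal complement, which is Euclidean. By \eqref{chi} and \eqref{main identity}, $\chi$ preserves both spaces and $\chi^2$ vanishes on the plane. So for any orthonormal basis $e_j$ of $\cS$,
\begin{equation}\label{screen}
\cD[u]=\sum_j\la A\chi e_j,\chi e_j\ra.
\end{equation}

\begin{lemma}\label{sign}
The following hold at any point where $s\le\beta$.
\begin{enumerate}
\item The form $\la A\,\cdot,\cdot\ra$ is nonnegative on $\cS$. In particular $\cD[u]\ge0$.
\item If $u_0$ and $u_1$ are admissible with the same gradient $k$ at the point, and $\na^2(u_0-u_1)\ge0$ on $k^\perp$, then $\cH[u_0]\ge\cH[u_1]$.
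\end{enumerate}
\end{lemma}
\begin{proof}
The form $\la A\,\cdot,\cdot\ra$ is Lorentzian on $E_1$ and nonnegative on $E_1^\perp$, so it has exactly one negative direction. Since $\la Ak,k\ra=-1$ and $Ak\perp\cS$, we obtain (1). In (2) we have $\cH[u_0]-\cH[u_1]=\tr(A(\chi_0-\chi_1))$. The function $\sigma$ depends only on $k$, so $\chi_0-\chi_1$ annihilates $k$ and $Qk$. The trace is thus the pairing of two nonnegative forms on $\cS$.
\end{proof}

We also need a uniform positive lower bound, although $A$ degenerates on $\{s=\beta\}$. The bound relies on $m\ne0$, through Proposition \ref{structure}(2). Let $\|\cdot\|$ be the norm of a fixed Riemannian metric on $M$.

\begin{lemma}\label{strict}
Let $K$ be a compact set of normalized vectors over $\{s>a\}$, and let $C>0$. There is $c>0$, depending only on $K$ and $C$, such that every admissible $u$ satisfies $\cD[u]\ge c$ at all points where $k\in K$ and $k(s)^2\le C(\beta^2-s^2)$.
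\end{lemma}
\begin{proof}
If not, there is a sequence of functions, points and values of $\beta$ that satisfy the hypotheses, along which $k$ converges in $K$ and $\cD[u]\to0$.

The form $\la(s^2-Q)\,\cdot,\cdot\ra$ vanishes on $E_3$ and is Lorentzian on $E_1\oplus E_2$. For this form, $k_1+k_2$ is unit timelike and is orthogonal to $W_1+W_2$ for all $W\in\cS$. Hence, with $c'>0$ depending only on $K$,
\[ \la AW,W\ra\ge c'\|W_1+W_2\|^2+(\beta^2-s^2)|W|^2\qquad\text{for }W\in\cS. \]
By \eqref{screen}, $\la A\chi Z,\chi Z\ra\le|Z|^2\cD[u]$ for $Z\in\cS$. So if $Z\in\cS$ and $|Z|$ stays bounded along the sequence, then $W=\chi Z$ satisfies
\begin{equation}\label{small}
W_1\to0,\qquad W_2\to0,\qquad k(s)\,W_3\to0.
\end{equation}

First take $Z=\zeta-\la\zeta,Qk\ra k$. Then $|Z|^2=|\zeta|^2$ and $\chi Z=\na_k\zeta$. In the limit, $\na\zeta$ therefore annihilates $k_1$ and $k_2$. Since $k_1$ is timelike, Proposition \ref{structure}(2) shows that $y\ne0$, and then that $k_2=0$. As $k$ is null, $k_3\ne0$. Thus $|\na_k\zeta|^2$ has a positive limit.

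Next take $Z=\na_k\zeta\in\cS$ and $W=\chi Z$, so that $\la W,\zeta\ra=|\na_k\zeta|^2$. Let $e,e'$ be the orthonormal basis of $E_3$ in the directions of $\na s$ and $T(s^2)$. By \eqref{small} and $\la W,k\ra=0$,
\[ \la k,e\ra W_3\to0,\qquad \la k,e\ra\la W,e\ra+\la k,e'\ra\la W,e'\ra\to0. \]
One of $\la k,e\ra$ and $\la k,e'\ra$ has a nonzero limit, and in either case $\la W,e'\ra\to0$. Since $\zeta_3$ is parallel to $e'$, we conclude that $\la W,\zeta\ra\to0$. This is a contradiction.
\end{proof}

\section{Closed hypersurfaces of constant mean curvature}
Let $\Sigma$ be a closed CMC hypersurface in $V$. The gradient lines of $\cT$ identify $V$ with $\R\times V_0$, where $V_0$ is an $S^{n-1}$-bundle over the circle. As $\Sigma$ is spacelike, its projection to $V_0$ is a local diffeomorphism, hence a finite covering. Since $\pi_1(V)=\mathbb Z$, the corresponding cover of $V$ again satisfies Assumption \ref{spacetime}. We pass to it, so that $\Sigma$ is a graph over $V_0$ and separates $V$.

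Let $f$ be the Gaussian normal coordinate of $\Sigma$, positive to the future. Fix $\delta_0>0$ such that $f$ is smooth on the tubular neighborhood $|f|<2\delta_0$. The future unit normal of its level sets is $-\bar\na f$. Since $\overline{Ric}=n\bar g$, the Raychaudhuri equation gives
\begin{equation}\label{parallel}
-\bar\Box f=H\ \text{ on }\Sigma,\qquad -\bar\Box f\le H+n\delta\ \text{ on }\{f=\delta\},\quad 0\le\delta\le\delta_0.
\end{equation}
We also write $f$ for $f\circ\pi$. For $0\le\delta\le\delta_0$ and $\beta>a$, the set
\[ \Sigma(\delta,\beta)=\{f=\delta,\ s=\beta\} \]
is a compact submanifold of codimension 2 in $M$. By \eqref{two forms},
\begin{equation}\label{df}
(r^2+s^2)|\na f|^2=-1+\frac{G_y(df)+G_s(df)}{s^2-y^2},\qquad G_s(df)=\frac{(T(s^2)f)^2}{p(s^2)}.
\end{equation}

We use three standard facts about causal curves.
\begin{enumerate}
\item[(C1)] If a causal curve is not a null pregeodesic, its endpoints are joined by a timelike curve \cite[Proposition 10.46]{ON}.
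\item[(C2)] If a null geodesic normal to a spacelike submanifold has a focal point before its endpoint, a timelike curve joins the submanifold to the endpoint \cite[Proposition 10.48]{ON}.
\item[(C3)] Move the initial and final points of a future null geodesic with velocity $k$ along curves with initial velocities $Z_0$ and $Z_1$. If $\la Z_1,k\ra<\la Z_0,k\ra$, then for small positive times the moved points are joined by a future timelike curve.
\end{enumerate}
For (C3), choose a variation whose field $Z$ has $\la Z,k\ra$ affine along the geodesic. The first variation of the squared speed is then $2\la\na_kZ,k\ra<0$ at every point.

\begin{prop}\label{no return}
For $0<\delta\le\delta_0$ and $\beta>a$, no future causal curve in $M$ runs from $\Sigma(\delta,\beta)$ to $\Sigma(0,\beta)$.
\end{prop}
\begin{proof}
Let $\cC$ be the set of pairs $(\delta,\beta)$ for which such a curve exists, and suppose that $\cC$ is not empty.

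\emph{Step 1: an extremal curve.} Along all these curves, $\cT$ takes values in one compact interval. By Lemma \ref{time}, the oscillation of $\operatorname{arsinh}s$ along them is uniformly bounded. By \eqref{df}, $\na f$ is timelike at all points over $\Sigma$ with $s$ large, and $f$ increases along future causal curves near such points. So a future causal curve on which $s$ stays large cannot reach $\pi^{-1}(\Sigma)$ from the future side. It follows that $\beta\le\beta_1$ on $\cC$ for some $\beta_1$, and that all the curves lie in one compact set. When parametrized by $\cT$ they are uniformly Lipschitz, and their uniform limits are causal. Hence $\cC$ is closed in $(0,\delta_0]\times(a,\infty)$.

Fix $(\delta',\beta')\in\cC$ and $\beta_0\in(a,\beta')$. Let $\kappa>0$ be so small that $\beta'-\kappa\log(\delta_0/\delta')\ge\beta_0$. Then the function
\[ \beta+\kappa\log\delta \]
attains its maximum on $\cC$, at a pair $(\delta,\beta)$ with $\beta_0\le\beta\le\beta_1$. We fix this pair. No future timelike curve runs from $\Sigma(\delta,\beta)$ to $\Sigma(0,\beta)$, for otherwise $\beta$ could be increased. By (C1) and (C3), the two submanifolds are joined by a null geodesic $\gamma:[0,\ell]\to M$ that is normal to both.

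Its velocity $k$ thus has the form
\[ k(0)=-\alpha_0\na f-q_0\na s,\qquad k(\ell)=-\alpha_1\na f+q_1\na s, \]
with $\alpha_0,\alpha_1>0$ because $k$ is null and future-directed. In particular $\la k,\zeta\ra=0$. By \eqref{two forms}, the conserved quantity $\la Qk,k\ra$ equals both $\alpha_0^2$ and $\alpha_1^2$. We scale the parameter so that $\alpha_0=\alpha_1=1$, and then $k$ is normalized. By Lemma \ref{convex}, $s\le\beta$ along $\gamma$ and $q_0,q_1>0$.

Let $b>q_0+q_1$. Apply (C3), moving the endpoints so that at time $\varepsilon$ they lie on $\Sigma(\delta-b\varepsilon,\beta+\varepsilon)$ and $\Sigma(0,\beta+\varepsilon)$. Here $\la Z_0,k\ra=b-q_0>q_1=\la Z_1,k\ra$. So $(\delta-b\varepsilon,\beta+\varepsilon)\in\cC$ for small $\varepsilon>0$, and maximality gives $1-\kappa b/\delta\le0$. Therefore
\begin{equation}\label{delta}
\delta\le\kappa(q_0+q_1).
\end{equation}

\emph{Step 2: an upper bound.} Since $q_0\ne0$, the Cauchy problem
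\[ |\na u_0|^2=0,\qquad u_0=\delta-f\ \text{ on }\{s=\beta\},\qquad \na u_0(\gamma(0))=k(0) \]
is noncharacteristic near $\gamma(0)$. Its characteristics are geodesics whose initial velocities are normalized, so the solution is admissible. The submanifold $\Sigma(\delta,\beta)$ is spacelike near $\gamma(0)$, since $k(0)$ is normal to it and not tangent to it. By (C2), it has no focal points on $\gamma([0,\ell))$. The method of characteristics therefore continues $u_0$ smoothly along $\gamma([0,\ell))$. In the same way, let $u_1$ be the admissible function near $\gamma(\ell)$ with $u_1=-f$ on $\{s=\beta\}$ and gradient $k(\ell)$ at $\gamma(\ell)$.

Let $\tau<\ell$ be close to $\ell$. At $\gamma(\tau)$, both functions vanish and have gradient $k$. Nearby points with $u_0<0$ lie in the chronological future of $\Sigma(\delta,\beta)$, and nearby points with $u_1=0$ lie in the causal past of $\Sigma(0,\beta)$. Hence $u_0\ge0$ on $\{u_1=0\}$ near $\gamma(\tau)$, and so $\na^2(u_0-u_1)\ge0$ on $k^\perp$. Lemma \ref{sign} and Proposition \ref{monotonicity} give
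\[ \cH[u_1](\gamma(\tau))\le\cH[u_0](\gamma(\tau))=\cH[u_0](\gamma(0))-\int_0^\tau\cD[u_0]. \]
By Lemma \ref{mean curvature} and \eqref{parallel}, $\cH[u_1](\gamma(\ell))=H$ and $\cH[u_0](\gamma(0))\le H+n\delta$. Letting $\tau\to\ell$ and using \eqref{delta}, we find
\begin{equation}\label{upper}
\int_0^\ell\cD[u_0]\le n\delta\le n\kappa(q_0+q_1).
\end{equation}

\emph{Step 3: a lower bound.} In this step all constants are independent of $\kappa$. Since $\beta_0\le\beta\le\beta_1$, the vectors $k(0)$ and $k(\ell)$ lie in a fixed compact set over $\{s>a\}$. So there are $\tau_0>0$, $C>0$ and a compact set $K$ of normalized vectors over $\{s>a\}$ with the following property. The geodesics with these initial data exist for parameters in $[-\tau_0,\tau_0]$, where their velocities lie in $K$ and $|\ddot s|\le C$.

Consider the end of $\gamma$ at which $q_i$ is larger, and let $\eta>0$ be the value of $|\dot s|$ there. Then $\eta$ is bounded above, and $\eta\ge c_1(q_0+q_1)$ for a constant $c_1>0$. Enlarge $C$ so that $\eta/(2C)\le\tau_0$. Within parameter distance $\eta/(2C)$ of this end we have $\eta/2\le|\dot s|\le3\eta/2$. In particular $\ell>\eta/(2C)$, because $\dot s$ changes sign along $\gamma$. At parameter distances between $\eta/(4C)$ and $\eta/(2C)$,
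\[ \beta^2-s^2\ge\beta_0(\beta-s)\ge\frac{\beta_0\eta^2}{8C}\ge\frac{\beta_0}{18C}\,\dot s^2. \]
Lemma \ref{strict} gives $\cD[u_0]\ge c$ on this interval, and Lemma \ref{sign} gives $\cD[u_0]\ge0$ on the rest of $\gamma$. Thus
\[ \int_0^\ell\cD[u_0]\ge\frac{c\,c_1}{4C}(q_0+q_1). \]
Since $q_0+q_1>0$, this contradicts \eqref{upper} when $\kappa$ is small.
\end{proof}

The two main theorems now follow together.

\begin{theorem}[Theorems \ref{SdS} and \ref{KdS}]
Let $V$ satisfy Assumption \ref{spacetime}. Then every closed CMC hypersurface $\Sigma$ in $V$ is invariant under all rotations.
\end{theorem}
\begin{proof}
Suppose that $\na f$ is spacelike at a point of $\Sigma(0,\beta)$ for some $\beta>a$. The hypersurface $\{s=\beta\}$ is timelike and $\na f$ is tangent to it. So it has a future timelike tangent vector at this point on which $df<0$. A short timelike curve in $\{s=\beta\}$ that ends with this velocity starts on $\Sigma(\delta,\beta)$ for a small $\delta>0$. This contradicts Proposition \ref{no return}.

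Thus $|\na f|^2\le0$ over $\Sigma$, and \eqref{df} gives
\[ G_y(df)+\frac{(T(s^2)f)^2}{p(s^2)}\le s^2-y^2\qquad\text{on }\Sigma,\text{ for all }s>a. \]
Both terms on the left are nonnegative. Let $s\to a$. If $a=0$ we get $G_y(df)=0$, so the orbits of $SO(n)$ are tangent to $\Sigma$. If $a>0$, then $p(s^2)\to0$ forces $T(a^2)f=a(1+a^2)\pl_\phi f=0$, so $\pl_\phi$ is tangent to $\Sigma$.
\end{proof}

\appendix
\section{Regularity and curvature of the auxiliary spacetime}
Here we prove Proposition \ref{structure}.

\subsection*{Regularity}
Write $T(-r^2)=(r^2+a^2)(\pl_t+\Omega(r)\pl_\phi+\Psi(r)\pl_\psi)$. Near a horizon $r=r_0$, use Kruskal coordinates on $B$ together with $\phi-\Omega(r_0)t$ and $\psi-\Psi(r_0)t$. In these coordinates
\[ \frac{G_r}{r^2+a^2}=g_B^{-1}-2\pl_t\,N-hN^2,\qquad N=\frac{\Omega-\Omega(r_0)}{h}\pl_\phi+\frac{\Psi-\Psi(r_0)}{h}\pl_\psi. \]
This is smooth, because $r_0$ is a simple zero of $h$. The original Killing fields $\pl_t$, $\pl_\phi$, $\pl_\psi$ are smooth as well. The isometry defining $V$ lifts by acting trivially on $s$ and $\psi$. This defines the bundle $M$.

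We turn to the axis and the set $\{s=a\}$. Let $\gamma_y=g_{S^{n-1}}^{-1}$ and $\gamma_s=(s^2-a^2)\pl_s^2+a^2(s^2-a^2)^{-1}\pl_\phi^2$. In the coordinates \eqref{x}, or in polar coordinates if $a=0$, we have $s^2+y^2=|x|^2+a^2$, $s^2y^2=a^2x_3^2$ and
\begin{equation}\label{euclid}
\frac{\gamma_y+\gamma_s}{s^2-y^2}=\sum_i\pl_i^2,\qquad \frac{s^2\gamma_y+y^2\gamma_s}{s^2-y^2}=\sum_{i<j}(x_i\pl_j-x_j\pl_i)^2+a^2\pl_3^2.
\end{equation}
Moreover $G_y=(1+y^2)\gamma_y-P(y^2)$ and $G_s=(1+s^2)\gamma_s+P(s^2)$, where
\[ P(\lambda)=\frac{T(\lambda)^2-a^2(1+\lambda)^2\pl_\phi^2}{p(\lambda)} \]
is rational in $\lambda$ and has no pole in $[0,\infty)$. Let $\rho$ be any rational function with no pole in $[0,\infty)$. Then
\[ \frac{\rho(y^2)G_y+\rho(s^2)G_s}{s^2-y^2} \]
is a combination of the tensors \eqref{euclid} and of products of $\pl_t$, $\pl_\phi$, $\pl_\psi$. The coefficients are divided differences, hence regular symmetric rational functions of $y^2$ and $s^2$, hence smooth functions of $x$. Taking $\rho=(r^2+\lambda)^{-1}$ and $\rho=\lambda(r^2+\lambda)^{-1}$ shows that $g^{-1}$ and $Qg^{-1}$ are smooth on $M$. The determinant of \eqref{g} gives
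\begin{equation}\label{volume}
d\mathrm{vol}_g=\mathrm{const}\cdot(r^2+y^2)(r^2+s^2)r^{n-3}\,dt\,dr\,dx\,d\psi,
\end{equation}
where $dx=(s^2-y^2)s^{n-3}ds\,d\mathrm{vol}_{S^{n-1}}$ and $dt\,dr$ is the area form of $g_B$. This density is smooth and positive, so $g$ is a smooth Lorentzian metric on $M$.

\subsection*{Curvature}
Let $a>0$. We use the following result of \cite{CLP,KF}; see also \cite[Sections 4 and 5]{FKK}. For $\mu=1,2,3$, let $U_\mu=\prod_{\nu\ne\mu}(z_\nu^2-z_\mu^2)$ and $X_\mu=c_0+c_1z_\mu^2+c_2z_\mu^4+b_\mu z_\mu$, with arbitrary constants $c_j$ and $b_\mu$. The six-dimensional Kerr--NUT metric with inverse
\[ \sum_\mu\frac1{U_\mu}\Big[X_\mu\pl_{z_\mu}^2+\frac{(z_\mu^4\pl_{\psi_0}-z_\mu^2\pl_{\psi_1}+\pl_{\psi_2})^2}{X_\mu}\Big] \]
is Ricci-flat. It carries a solution $F$ of \eqref{CKY} with $\zeta=\pl_{\psi_0}$, and $-F^2=z_\mu^2$ on the $\mu$-th plane. These are identities between rational functions, so they survive complex substitutions. We recover \eqref{g} by taking
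\[ (z_1,z_2,z_3)=(ir,y,s),\qquad X_\mu=p(z_\mu^2)+b_\mu z_\mu,\qquad (b_1,b_2,b_3)=(-2im,0,0), \]
and $\lambda^2\pl_{\psi_0}-\lambda\pl_{\psi_1}+\pl_{\psi_2}=T(\lambda)$. In particular $\pl_{\psi_0}=\pl_\psi$.

Let $a=0$. The Myers--Perry metric \cite{MP} in dimension $n+3$, with one rotation parameter $\alpha$ and mass parameter $\mu$, is Ricci-flat. With $X=r^2+\alpha^2-\mu r^{2-n}$ and $Y=\alpha^2-z^2$, its inverse is
\[ \frac{1}{r^2+z^2}\Big[X\pl_r^2-\frac{((r^2+\alpha^2)\pl_\tau+\alpha\pl_\varphi)^2}{X}+Y\pl_z^2+\frac{(Y\pl_\tau+\alpha\pl_\varphi)^2}{Y}\Big]+\frac{\alpha^2g_{S^{n-1}}^{-1}}{r^2z^2}. \]
By \cite{FK}, it carries a solution of \eqref{CKY} with $\zeta=\pl_\tau$. The eigenvalues of $-F^2$ are $-r^2$ and $z^2$ on the two planes, and $0$ on the sphere. The substitution $\alpha=i$, $\mu=-2m$, $z=s$, $\pl_\tau=\pl_\psi$, $\alpha\pl_\varphi=\pl_t$ turns this metric into $-g$. Changing the signs of the metric and of $F$ preserves \eqref{CKY} and Ricci-flatness.

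In both cases we obtain (1), and $g$ is Ricci-flat on a dense set, hence everywhere.

\subsection*{The derivative of $\zeta$}
The tensor $Q$ is invariant under $\zeta$, and $\na_\zeta Q=0$ by \eqref{CKY}. Hence $\na\zeta$ commutes with $Q$ and preserves each $E_i$. Let $(\lambda_1,\lambda_2,\lambda_3)=(-r^2,y^2,s^2)$ and $U_i=\prod_{j\ne i}(\lambda_i-\lambda_j)$. As $\zeta$ is the leading coefficient of $T(\lambda)$, its components are $\zeta_i=T(\lambda_i)/U_i$. By \eqref{g},
\[ |\zeta_1|^2=-|\na r|^2,\qquad |\zeta_2|^2=|\na y|^2,\qquad |\zeta_3|^2=|\na s|^2, \]
and the sum of these is
\[ |\zeta|^2=1+\frac{2mr^{4-n}}{(r^2+y^2)(r^2+s^2)}. \]
On $E_1$ and $E_3$, and on $E_2$ if $a>0$, the skew map $\na\zeta$ is a multiple of the unit boost or rotation. Compare the norms of the components in the identity $\na_\zeta\zeta=-\frac12\na|\zeta|^2$. Up to sign, the multiples on $E_1$, $E_2$, $E_3$ are
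\[ \tfrac12\pl_r|\zeta|^2,\qquad \tfrac12\pl_y|\zeta|^2,\qquad \tfrac12\pl_s|\zeta|^2, \]
first off the horizons and the axis, and then everywhere by continuity. Since $m\ne0$, the first is nonzero where $y=0$, the second is nonzero where $y\ne0$, and the third never vanishes. This proves (2). \qed

\end{document}
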